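# The complete Fisher–Hartwig expansion for the circular β-ensemble, and Haldane's expansion for Sine_β

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every β>0 we expand, to all orders, averages of products and ratios of complex powers of the characteristic polynomial of the circular β-ensemble. All integrable root and jump singularities and all smooth complex backgrounds are allowed, and the singularities may approach each other. The answer is a sum over all Fisher–Hartwig representations of the symbol. This proves the Forrester–Frankel conjectures for smooth backgrounds and extends the Basor–Tracy formula to all β and all orders. We deduce the complete large-distance expansion of every correlation function of Sine_β, with all amplitudes explicit.

## 1. Introduction

Kieburg and Guhr [KG], following Basor and Forrester [BF], derived determinantal formulas for averages of ratios of characteristic polynomials when the eigenvalue density contains a squared Vandermonde determinant. For general β no such formulas are available. We show that the asymptotics can nevertheless be found completely. The Knizhnik–Zamolodchikov (KZ) equations take the place of the determinants.

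### 1.1 Results

Put κ=β/2. Let $w_1,\dots,w_N$ on the unit circle $\mathbb T$ have density proportional to $\prod_{i<j}|w_i-w_j|^\beta$. Set $D_N(f)=\mathbb E\prod_i f(w_i)$, where
$$f(w)=e^{V(w)}\prod_{j=1}^k(1-z_j/w)^{a_j}(1-w/z_j)^{b_j},\qquad \operatorname{Re}(a_j+b_j)>-1. \tag{1}$$
The $z_j\in\mathbb T$ are distinct and powers are principal. The function $V=\sum_{p\ne0}V_pw^p=V_++V_-$ is smooth and complex, and is split according to the sign of $p$. The usual root and jump parameters are $(a_j+b_j)/2$ and $(b_j-a_j)/2$. Define
$$\delta=\min\{1,\min_{i\neq j}|z_i-z_j|\},\qquad Q=\{m\in\mathbb Z^k:\textstyle\sum m_j=0\},\qquad \Delta=\kappa^{-1}\textstyle\sum_j a_jb_j,$$
$$\mathcal C(a,b)=\lim_{N\to\infty}N^{-ab/\kappa}\prod_{i=0}^{N-1}\frac{\Gamma(1+\kappa i)\Gamma(1+\kappa i+a+b)}{\Gamma(1+\kappa i+a)\Gamma(1+\kappa i+b)},$$
$$\mathcal G=\exp\frac1\kappa\Big(\sum_{p\ge1}pV_pV_{-p}-\sum_j\big(a_jV_+(z_j)+b_jV_-(z_j)\big)\Big)\prod_{i\ne j}(1-z_i/z_j)^{-a_ib_j/\kappa}.$$

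**Theorem 1.** Fix β>0, $k$ and $V$. There are functions $c_p(a,b;z)=O(\delta^{-p})$, polynomial in $(a,b)$ and smooth in $z$, with the following property. Put
$$\mathcal R_N^P(a,b)=N^{\Delta}\,\mathcal G\prod_j\mathcal C(a_j,b_j)\Big(1+\sum_{p=1}^Pc_p(a,b;z)N^{-p}\Big).$$
Let $\mathcal K$ be a compact set of exponents satisfying (1), and let $K>0$. For all large $r$, and all $P$ large in terms of $r$, there is $C$ such that
$$\Big|D_N(f)-\sum_{m\in Q,\ |m|\le r}z^{Nm}\,\mathcal R_N^P(a-m,b+m)\Big|\le C\,\mathfrak M\,(N\delta)^{-K}$$
whenever $(a,b)\in\mathcal K$ and $N\delta\ge C$. Here $z^{Nm}=\prod_j z_j^{Nm_j}$, and:

* One can always take $\mathfrak M=\delta^{-\sigma}$, with σ independent of $K$.
* If all $\operatorname{Re}(a_j+b_j)\ge0$, one can take $\mathfrak M=D_{\lceil1/\delta\rceil}(|f|)$.

If $V=0$, then $c_p$ is a polynomial of degree at most $p$ in the quantities $z_i/(z_i-z_j)$.

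In particular, the error can be made smaller than any power of $N$, uniformly for $\delta\ge N^{-1+\epsilon}$.

Let $\rho_k$ be the $k$-point correlation function of Sine_β, with intensity $1/2\pi$. Put
$$A_m=\prod_{i=1}^{|m|}\frac{\Gamma(1+i/\kappa)}{\Gamma(1-(i-1)/\kappa)}.$$

**Theorem 2.** Let β>0 and $k\ge2$. There are homogeneous polynomials $\Pi_{m,p}$ of degree $p$ in the $(y_i-y_j)^{-1}$ such that, for every $K$ and for $r,P$ large as above,
$$(2\pi)^k\rho_k(y)=\sum_{m\in Q,\,|m|\le r}e^{\mathrm i m\cdot y}\prod_jA_{m_j}\prod_{i<j}|y_i-y_j|^{4m_im_j/\beta}\Big(1+\sum_{p=1}^P\Pi_{m,p}\Big)+O(d^{-K}),$$
uniformly as $d=\min_{i\ne j}|y_i-y_j|\to\infty$.

The coefficients are computed by the finite recursions (7) and (8) and by formula (11) below. For $k=2$ the expansion begins
$$4\pi^2\rho_2(0,y)\sim\Big(1-\frac4{\beta y^2}+\cdots\Big)+2\sum_{m\ge1}\frac{A_m^2}{y^{4m^2/\beta}}\Big(\cos my+\frac{4m(m^2-\kappa)}{\kappa^2}\frac{\sin my}{y}+\cdots\Big),$$
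in agreement with the classical formulas at β=1, 2, 4.

**Corollary 3.** Let $\mathcal N(y)$ be the number of points of Sine_β in $[0,y]$. There are polynomials $q_p$ such that for real $s$, as $y\to\infty$,
$$\mathbb E e^{2\pi \mathrm is\mathcal N(y)}\sim\sum_{t\in s+\mathbb Z}\mathcal C(t,-t)^2e^{\mathrm ity}y^{-4t^2/\beta}\Big(1+\sum_{p\ge1}q_p(t)y^{-p}\Big).$$

### 1.2 Previous results

*The case β=2.* Here $D_N$ is a Toeplitz determinant. Basor and Tracy [BT] conjectured that its leading behaviour is a sum over the $m$ that maximize $\operatorname{Re}\Delta(a-m,b+m)$. Deift, Its and Krasovsky [DIK] proved this. The periodic structure to all orders was conjectured in [Ko]; see also [IAC]. I know of no earlier proof of it for general symbols.

*General β.* Forrester and Frankel [FF] conjectured the leading part of the term $m=0$. The best previous result is that of Chhaibi, Méliot, Najnudel and Nikeghbali [CMNN]. They prove this leading term for real root exponents, with a power saving and with approaching singularities. They also treat imaginary jump parameters, genuine jumps in a neighbourhood of zero, and real analytic backgrounds for root singularities. What is new in Theorem 1 is the full range of exponents, smooth complex backgrounds, the sum over representations, and the expansion to all orders.

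*Sine_β.* The form of Theorem 2 was predicted by Haldane [H] and Forrester [F1]. Gangardt and Kamenev [GK] obtained the pair amplitudes by the replica method. Integral formulas exist for even β [F2] and for rational β [Ha]. For general β, decay bounds were proved in [QV, DM]. Assiotis [A] found the leading term of the truncated pair correlation, and lists the complete expansion and pointwise asymptotics for $k\ge3$ as open. The paper [CMNN] announces an unpublished companion containing further Fourier corrections and connected three- and four-point terms. I have not seen it, and it may overlap with Theorem 2.

### 1.3 Method

The Szegő recursion writes $D_N$ as a weighted expectation for a Markov chain. Diagonalizing its transfer operator to high order produces denominators $1-z^m$, which vanish at a dense set of configurations. We identify the transfer operator with the $\mathfrak{sl}_2$ dynamical difference operator of Tarasov and Varchenko [TV]. Its compatibility with the KZ equations, which we verify directly, shows that these poles cancel.

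Each subleading amplitude is then an analytic continuation of the leading one, so it suffices to compute the latter for small exponents. Continuation from small exponents is used for the leading term in [CMNN]. Gaussian integration by parts, which we use for high Fourier modes, plays a similar role in [A].

## 2. Setup

### 2.1 Replacing the background by further sites

A *site system* consists of distinct nonzero points $z_l$ and exponents $a_l,b_l$, indexed by a finite set $I\supset\{1,\dots,k\}$. Each site $l>k$ is *inner* ($|z_l|<1$, $b_l=0$) or *outer* ($|z_l|>1$, $a_l=0$). The set of points is invariant under $z\mapsto1/\bar z$. The symbol
$$f(w)=\prod_{l\in I}(1-z_l/w)^{a_l}(1-w/z_l)^{b_l}$$
has the form (1).

Put $\zeta_l=1/\bar z_l$ for outer sites and $\zeta_l=z_l$ otherwise. Put $d_l=1$ for $l\le k$ and $d_l=(1-|\zeta_l|)^{-1}$ otherwise. Let
$$\mathfrak N_s=\sum_l(|a_l|+|b_l|)d_l^s .$$

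**Convention.** Constants $C,c>0$ may depend on β, $k$, $\mathcal K$, the orders of expansions and moments in use, and upper bounds for finitely many $\mathfrak N_s$. They do not otherwise depend on the site system.

It suffices to prove Theorem 1 for site systems, with this uniformity and with bounds on the degree and the $z$-derivatives of $c_p$. Indeed, with $r_p=1-1/(2p)$ and $\xi=e^{2\pi \mathrm i/L}$,
$$w^{-p}=-\lim_{L\to\infty}\frac{p\,r_p^{-p}}L\sum_{l=1}^L\xi^{-lp}\log(1-r_p\xi^l/w)$$
uniformly on $\mathbb T$, and likewise for $w^p$. So $V$ is a uniform limit of backgrounds of site systems with
$$\mathfrak N_s\le C+\sum_p(2|p|)^{s+1}|V_p|.$$
These backgrounds are bounded in every $C^s$, so they converge in $C^\infty$. Hence $D_N$, $\mathcal G$ and $\mathfrak M$ converge. By Arzelà–Ascoli, all the $c_p$ converge along a subsequence. From now on $f$ comes from a site system.

### 2.2 The Markov chain

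Let $\alpha_1,\alpha_2,\dots$ be independent and rotation invariant, with $|\alpha_n|^2\sim\mathrm{Beta}(1,\kappa n)$. Let η be uniform on $\mathbb T$ and independent of them. Let $\mathcal F_n$ be generated by $\alpha_1,\dots,\alpha_{n-1}$. For $|\zeta|\le1$ set $u_1=1$, $B_1=\zeta$, and
$$u_{n+1}=u_n(1-\alpha_nB_n),\qquad B_{n+1}=\zeta\,\frac{B_n-\bar\alpha_n}{1-\alpha_nB_n}. \tag{2}$$
Then $|B_n(\zeta)|\le|\zeta|$, and $B_n=\zeta^n\bar u_n/u_n$ on $\mathbb T$. Logarithms are continuous in ζ and vanish at 0. We use two known facts.

* The polynomial $\prod_{i\le N}(1-\zeta/w_i)$ has the law of $u_N(1-\eta B_N)$ ([KN], in the form used in [CN]).
* In the open disc, $\log u_n$ converges to a field $\log u_\infty$ with the law of $\sum_{p\ge1}g_p\zeta^p/\sqrt{\kappa p}$, where the $g_p$ are independent standard complex Gaussians [JM, CN].

The state $\mathbf x_n$ has coordinates $x_l=B_n(z_l)$. At an outer site we use only $x_l^{-1}:=\overline{B_n(\zeta_l)}$. Put
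$$W_n=\prod_lu_n(\zeta_l)^{a_l}\,\overline{u_n(\zeta_l)}^{\,b_l},\qquad\Theta(x)=\prod_l(1-x_l)^{a_l}(1-x_l^{-1})^{b_l}.$$
Then
$$D_N(f)=\mathbb E[W_N\Theta(\eta\mathbf x_N)]. \tag{3}$$

We use Taylor's formula in the following form. Suppose φ has $C^{2P+2}$ norm at most $L$ on $|\alpha|\le\frac12$, and $|\varphi(\alpha)|\le L(1-|\alpha|)^{-C}$ on the disc. Then for $n\ge C$,
$$\mathbb E\varphi(\alpha_n)=\sum_{p\le P}\frac{p!\,[\alpha^p\bar\alpha^p]\varphi}{(\kappa n+1)\cdots(\kappa n+p)}+O(Ln^{-P-1}). \tag{4}$$
The brackets denote Taylor coefficients. The region $|\alpha|>\frac12$ contributes an exponentially small amount.

**Lemma 4.** There are $q_0>1$ and $\sigma\ge0$ such that, for every $q\ge1$:

(a) $\mathbb E[|W_{n+1}/W_n|^q\mid\mathcal F_n]\le1+C/n$ for $n\ge C$. If all $\operatorname{Re}(a_j+b_j)\ge0$, this holds for all $n\ge1$.

(b) $\|B_n(\zeta)\|_q+\|\log u_\infty(\zeta)-\log u_n(\zeta)\|_2\le C(1-|\zeta|)^{-2}n^{-1/2}$.

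(c) $\|W_n\|_{q_0}\le\|W_n\Theta(\eta\mathbf x_n)\|_{q_0}\le Cn^\sigma$ for $n\delta\ge1$.

(d) For either choice of $\mathfrak M$ we have $\mathfrak M\ge1$, and $\mathbb E|W_n|\le C\mathfrak M(n\delta)^\sigma$ for $n\delta\ge1$.

*Proof.* (a) This is (4) with $P=0$. In the second case the ratio is bounded.

(b) From $|B_{n+1}|\le|\zeta|(|B_n|+|\alpha_n|)$ we get $|B_n|\le|\zeta|^n+\sum_{i<n}|\zeta|^{n-i}|\alpha_i|$. Now use $\|\alpha_i\|_q\le Cn^{-1/2}(1+n-i)$. The increments of $\log u_n$ are martingale differences with conditional variance at most $C|B_n|^2/n$, which gives the second bound.

(c) The first inequality is Jensen's inequality in η, since $\log|\Theta(\eta x)|$ has mean zero. For the second, choose $q_0>1$ with $q_0\operatorname{Re}(a_j+b_j)>-1$ on $\mathcal K$, and tilt the $n$-point ensemble by $\prod|f(w_i)|^{q_0}$.

Given the other points, $w_1$ has density proportional to $|f|^{q_0}|U|^\beta$, with $U$ a polynomial of degree less than $n$. By Bernstein's inequality, $|U|\ge\|U\|_\infty/2$ on an arc of length $1/n$. On half of that arc, $|f|\ge cn^{-C}$. For $\epsilon\le1/(2n)$, the integral of $|f|^{q_0}$ over the ε-neighbourhood of $\{z_1,\dots,z_k\}$ is at most $Cn^C\epsilon^c$. So for a suitable $\epsilon=cn^{-C}$, this neighbourhood contains no point with tilted probability at least ½.

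On that event, replacing $z_j$ by $(1-\epsilon/n)z_j$ changes $\log\prod_i(1-z_j/w_i)$ by $O(1)$. It therefore suffices to bound the moment with the evaluation points $\zeta_1,\dots,\zeta_k$ moved inside in this way. The first $C$ steps of (2), and the step with η, now contribute deterministic factors at most $Cn^C$. The other steps contribute $\prod_i(1+C/i)$, as in (a).

(d) For $\mathfrak M=\delta^{-\sigma}$ use (c). For the other choice, Jensen's inequality gives $\mathfrak M\ge1$ and $\mathbb E|W_{\lceil1/\delta\rceil}|\le\mathfrak M$. Then use (a), enlarging σ if necessary. ∎

## 3. The transfer operator and the KZ equations

Consider monomials $x^\omega$ with $\omega\in\mathbb Z^I$, where $\omega_l\ge0$ at inner sites and $\omega_l\le0$ at outer sites. Let $\Omega\supset Q$ be the set of such ω with $\sum\omega_l=0$, and let $\mathcal P$ be the span of these monomials. For $G=\sum G_\omega x^\omega\in\mathcal P$ put
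$$\mu_n(G)=\mathbb E[W_nG(\mathbf x_n)],\qquad\langle\omega\rangle=1+\sum_ld_l|\omega_l|,\qquad\|G\|_{(s)}=\sum|G_\omega|\langle\omega\rangle^s.$$
Write $[G]_0$ for the constant term. Note that
$$|z^\omega|\le1-1/\langle\omega\rangle\qquad(\omega\in\Omega\setminus Q). \tag{5}$$

Define $Zx^\omega=z^\omega x^\omega$, $M_lx^\omega=\omega_lx^\omega$, and
$$E_l=x_l(a_l-M_l),\qquad F_l=x_l^{-1}(b_l+M_l),\qquad H_l=b_l-a_l+2M_l.$$
These are commuting $\mathfrak{sl}_2$-triples, and they preserve the sign constraints. Let $E,F,H,a_*,b_*$ denote the sums of $E_l,F_l,H_l,a_l,b_l$ over $I$. Since $\sum_l(|a_l|+|\omega_l|)(\langle\omega\rangle+d_l)^s\le C\langle\omega\rangle^{s+1}$, we have $\|EG\|_{(s)}\le C\|G\|_{(s+1)}$, and similarly for $F$.

With $\tau=\kappa n+b_*$, define formal series in $1/n$ acting on $\mathcal P$:
$$S(n)=\sum_{p\ge0}s_pE^pF^p=\sum_{p\ge0}n^{-p}S_p,\qquad s_p=\frac{\kappa n}{p!\,\tau(\tau-1)\cdots(\tau-p)},\qquad T(n)=S(n)Z.$$
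Then $S_0=1$, $S_1=(EF-b_*)/\kappa$ and $[S_11]_0=\Delta$.

**Lemma 5.** For $n\ge C$,
$$\mu_{n+1}(G)=\sum_{p\le P}n^{-p}\mu_n(S_pZG)+O\big(n^{-P-1}\|G\|_{(C)}\,\mathbb E|W_n|\big).$$

*Proof.* By (2), $W_{n+1}\mathbf x_{n+1}^\omega=W_nz^\omega\varphi(\alpha_n)$, where, at $x=\mathbf x_n$,
$$\varphi(\alpha)=x^\omega\prod_l(1-\alpha x_l)^{a_l-\omega_l}(1-\bar\alpha/x_l)^{b_l+\omega_l}.$$
This is the weight ratio times $|\omega|_1$ Möbius factors of modulus at most one. So (4) applies with $L=C\langle\omega\rangle^{2P+2}$.

Next, $e^{-\alpha E}x^\omega=x^\omega\prod(1-\alpha x_l)^{a_l-\omega_l}$ and $e^{-cF}x^\omega=x^\omega\prod(1-c/x_l)^{b_l+\omega_l}$. Composing these, with $\varrho=1-|\alpha|^2$, gives the identity of Taylor series
$$\varphi=\varrho^{b_*}e^{-\alpha E}e^{-\bar\alpha F/\varrho}x^\omega.$$
Its rotation-invariant part is $\sum_p(p!)^{-2}|\alpha|^{2p}\varrho^{b_*-p}E^pF^px^\omega$. The beta integral gives $\mathbb E|\alpha_n|^{2p}\varrho^{b_*-p}=(p!)^2s_p$. ∎

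The next lemma is the $\mathfrak{sl}_2$ case of the compatibility found in [TV], for our modules.

**Lemma 6.** For $j\le k$, $T(n)$ commutes on $\mathcal P$ with
$$h_j(n)=(\kappa n+a_*+1)M_j-E_jF+L_j,\qquad L_j=\sum_{i\in I\setminus j}\frac{z_j}{z_j-z_i}\big(E_iF_j+F_iE_j+\tfrac12H_iH_j\big).$$

*Proof.* On $\mathcal P$, $H$ is the scalar $v=b_*-a_*$. Put $\lambda=\tau-v+1=\kappa n+a_*+1$ and
$$X=\sum_pps_pE_jE^{p-1}F^p,\qquad X'=\sum_pps_pE^pF^{p-1}F_j.$$
Then $[M_j,S]=X-X'$. The $\mathfrak{sl}_2$ relations give
$$FE^pF^p=E^pF^{p+1}+p(p+1-v)E^{p-1}F^p\quad\text{on weight }v,$$
$$E^pF^pE=E^{p+1}F^p+p(p+1-v)E^pF^{p-1}\quad\text{on weight }v-2.$$
Since $s_{p-1}=p(\tau-p)s_p$, we get $E_jFS=\lambda X$ and $SEF_j=\lambda X'$. Each summand of $L_j$ is a multiple of a split Casimir, so $L_j$ commutes with $E$ and $F$. Therefore
$$h_jS=S(\lambda M_j-EF_j+L_j).$$
Conjugation by $Z$ multiplies $E_iF_l$ by $z_i/z_l$. It follows that the last bracket equals $Zh_jZ^{-1}$. ∎

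Write $h_j(n)=\kappa nM_j+h_j^0$ and $\partial_j=z_j\,\partial/\partial z_j$.

**Proposition 7.** Treat the $z_l$ as indeterminates. There are unique formal series $\Psi(n)=n^\Delta\sum_{p\ge0} n^{-p}\Psi_p$ of linear functionals on $\mathcal P$, and $Y(n)=n^{-\Delta}\sum_{p\ge0} n^{-p}Y_p$ of elements of $\mathcal P$, with coefficients rational in $z$, such that
$$\Psi_0=[\,\cdot\,]_0,\qquad Y_0=1,\qquad\Psi(n+1)=\Psi(n)T(n),\qquad T(n)Y(n+1)=Y(n).$$
Both $\Psi_p$ and $Y_p$ are supported on $|\omega|_1\le2p$. They are polynomial in the exponents, with degree bounded in terms of $p$. They are regular at every site system. For exponents in a bounded set, and any product $\mathfrak d$ of $g\ge0$ of the $\partial_1,\dots,\partial_k$,
$$|\mathfrak d\Psi_p(x^\omega)|\le C\delta^{-p-g}\langle\omega\rangle^C,\qquad\|\mathfrak dY_p\|_{(s)}\le C\delta^{-p-g}. \tag{6}$$
If $I=\{1,\dots,k\}$, then $\Psi_p(x^\omega)$ is a polynomial of degree at most $p$ in the $z_i/(z_i-z_j)$.

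*Proof.* At order $p$ the equation for Ψ reads
$$\Psi_p(1-Z)=\sum_{i=1}^p\Psi_{p-i}\Big(S_iZ-\binom{\Delta-p+i}{i}\Big). \tag{7}$$
This determines $\Psi_p(x^\omega)$ for $\omega\ne0$. The equation of order $p+1$, evaluated on 1, reads
$$p\,\Psi_p(1)=-\Psi_p(S_11-\Delta)-\sum_{i=2}^{p+1}\Psi_{p+1-i}\Big(S_i1-\binom{\Delta-p-1+i}{i}\Big). \tag{8}$$
Since $S_11-\Delta$ has no constant term, (8) is vacuous for $p=0$ and determines $\Psi_p(1)$ for $p\ge1$.

For $Y$ the equation of order $p$ is
$$(1-Z)Y_p=\sum_{i=1}^p\sum_{i'=0}^i\binom{-\Delta-p+i}{i'}S_{i-i'}ZY_{p-i}.$$
It determines the nonconstant part of $Y_p$. The constant term at order $p+1$ determines $p[Y_p]_0$. This proves existence, uniqueness, and the claims on support and polynomiality. It also shows that every solution of the same form is a scalar multiple of Ψ or $Y$.

We have $\partial_jT=TM_j$ and $h_j(n+1)=h_j(n)+\kappa M_j$. By Lemma 6, $\kappa\partial_j\Psi-\Psi h_j(n)$ and $\kappa\partial_jY+h_j(n)Y$ are again solutions. They have the same form, because $\Psi_0M_j=0$ and $M_j1=0$. Comparing leading terms, they equal $-\gamma_j\Psi$ and $\gamma_jY$, where $\gamma_j=[h_j^01]_0$. This gives the KZ equations
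$$\kappa\Psi_{p+1}M_j=\kappa\partial_j\Psi_p-\Psi_p(h_j^0-\gamma_j),\qquad\kappa M_jY_{p+1}=-\kappa\partial_jY_p-(h_j^0-\gamma_j)Y_p. \tag{9}$$

The function $y=z_j/(z_j-z_i)$ satisfies $\partial_jy=-\partial_iy=y-y^2$. It is bounded by $1/\delta$ if $i\le k$, and by $d_i$ otherwise. Hence $\|(\mathfrak dh_j^0)G\|_{(s)}\le C\delta^{-1-g}\|G\|_{(C)}$.

Regularity and (6) now follow by induction on $p$, for all $g$ and $s$ at once. We compute the ω-component as follows.

* For $\omega\notin Q$, use (7) or its analogue for $Y$. By (5), dividing by $1-z^\omega$ costs only powers of $\langle\omega\rangle$.
* For $\omega\in Q\setminus\{0\}$, use (9) with an index $j$ such that $\omega_j\ne0$. We divide only by $\kappa\omega_j$.
* For $\omega=0$, use (8) or its analogue for $Y$.

The last assertion follows from the same induction, because the first case does not occur. ∎

**Shifts.** For $m\in Q$, a superscript $m$ means that $(a,b)$ is replaced by $(a-m,b+m)$. Write $\Delta_m=\Delta(a-m,b+m)$. From the definitions,
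$$T(x^mG)=z^mx^mT^mG,\qquad\mu_n(x^mG)=z^{nm}\mu_n^m(G).$$
By polynomiality, (6) holds for $\Psi^m_p$ and $Y^m_p$ with an extra factor $\langle m\rangle^C$. Moreover,
$$\Psi^{m'}(n)\big(x^{m-m'}Y^m(n)\big)=\mathbf 1_{m=m'}. \tag{10}$$
Indeed, the left side is multiplied by $z^{m-m'}$ under $n\mapsto n+1$. If $m\ne m'$, it therefore has no first nonzero coefficient. If $m=m'$, it is a shift-invariant power series in $1/n$, hence the constant 1.

**The coefficients $c_p$.** Let $\theta(\omega)=\prod_l\theta_l(\omega_l)$ be the coefficient of $x^\omega$ in Θ. Off the circle, $\theta_l$ is a signed binomial coefficient. For $j\le k$,
$$\theta_j(i)=\frac{(-1)^i\,\Gamma(1+a_j+b_j)}{\Gamma(1+a_j-i)\Gamma(1+b_j+i)}.$$
Thus $\theta(\omega)=\theta^m(\omega-m)$. Define $c_p$ by
$$\theta(0)\,c_p=\sum_\omega\theta(\omega)\Psi_p(x^\omega). \tag{11}$$

To see that $c_p$ is a polynomial, let $\omega_j>0$. Then $\theta_j(\omega_j)/\theta_j(0)$ has denominator $(b_j+1)\cdots(b_j+\omega_j)$. If $b_j=-i$ with $1\le i\le\omega_j$, the span of the monomials with $j$-th exponent at least $i$ is invariant under $E,F,Z$ and does not contain 1. By (7), every $\Psi_p$ vanishes on it. So this denominator divides $\Psi_p(x^\omega)$. The case $\omega_j<0$ is symmetric.

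Write $\omega=(\omega',\omega'')$ for the parts on and off the circle. For $l>k$ and $0<|i|\le J$ we have $|\theta_l(i)|\le C(|a_l|+|b_l|)$. Therefore
$$\sum_{|\omega''|_1\le J}\ \langle\omega''\rangle^s\prod_{l>k}|\theta_l(\omega_l)|\le e^{C\mathfrak N_s}. \tag{12}$$
With (6), this gives $\mathfrak dc_p=O(\delta^{-p-g})$ for $(a_j,b_j)_{j\le k}$ near 0, and so on bounded sets by polynomiality. Thus $c_p$ has all the properties required in Theorem 1 and §2.1.

## 4. The amplitude for small unimodular weights

Put $\mathcal A=\mathcal G\prod_j\mathcal C(a_j,b_j)/\theta(0)$. Dividing by $\theta(0)$ removes the factors $i=0$ from the products defining $\mathcal C$. So $\mathcal A$ is holomorphic in all the exponents.

**Lemma 8.** Suppose that $b_{l'}=-\bar a_l$ whenever $z_{l'}=1/\bar z_l$, and that $-\Delta<1/20$. Then $n^{-\Delta}\mathbb EW_n\to\mathcal A$.

*Proof.* In this proof constants may depend on the site system. Put $e_l(u)=\exp(2\mathrm i\operatorname{Im}(a_l\log u))$. Then $W_n$ is the product of the $e_l(u_n(z_l))$ over the circle and inner sites.

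Let $R=1-n^{-4}$ and $n_2=n^{17}$. For $j\le k$, $n\le t\le n_2$ and $|x|\le1$, define
$$G_t^j(x)=\mathbb E\prod_{i=t}^{n_2-1}e_j(1-\alpha_iB_i),$$
where (2) is run at $\zeta=Rz_j$ from $B_t=x$.

*Step 1: regularity.* The product $\prod_i(1-\alpha_iB_i)$ is affine in $x$ and has no zero in the closed disc. So it equals $U(1-gx)$ with $|g|<1$. The substitution $(x,\alpha_i)\mapsto(e^{\mathrm i\phi}x,e^{-\mathrm i\phi}\alpha_i)$ shows that $G_t^j$ is radial. Averaging over the phase of $x$ gives
$$G_t^j(x)=\sum_p\gamma_p|x|^{2p},\qquad|\gamma_p|\le\Big|\binom{a_j}p\binom{b_j}p\Big|\le C(1+p)^{-2}.$$
Hence $G_t^j(x)$ and $G_t^j(Rx)$ have the form $\psi(1-|x|^2)$, with ψ bounded and $|\psi^{(i)}(s)|\le C_is^{1/2-i}$ for $i\ge1$. Put
$$\Gamma_t^j(\alpha,x)=e_j(1-\alpha x)\,G^j_{t+1}\Big(R\,\frac{x-\bar\alpha}{1-\alpha x}\Big),$$
so that $G_t^j(x)=\mathbb E\Gamma_t^j(\alpha_t,x)$. We have
$$1-\Big|\frac{x-\bar\alpha}{1-\alpha x}\Big|^2=(1-|x|^2)\frac{1-|\alpha|^2}{|1-\alpha x|^2}.$$
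So for $|\alpha|\le\frac12$, all α-derivatives of $\Gamma_t^j$ are uniformly bounded and uniformly ½-Hölder in $x$. It follows that $G^j_t-G^j_{t+1}$ and $\Gamma^j_t-\Gamma^j_{t+1}$ are $O(n^{-1/2})$. By interpolation, the first α-derivatives of the latter are $O(n^{-1/4})$.

*Step 2: decoupling.* Condition on $\mathcal F_n$. Put $\xi_t^j=B_t(Rz_j)$ and
$$\tilde W_t=\prod_je_j\big(u_t(Rz_j)/u_n(Rz_j)\big),\qquad v_t=\mathbb E\Big[\tilde W_t\prod_jG_t^j(\xi_t^j)\Big].$$
Taylor expansion of $\mathbb E\prod_j\Gamma_t^j-\prod_j\mathbb E\Gamma_t^j$ in $\alpha_t$ gives
$$v_{t+1}-v_t=\frac1{\kappa t+1}\sum_{i\ne j}v_t^{ij}+O(t^{-3/2}),\qquad v_t^{ij}=\mathbb E\Big[\tilde W_t\,\partial_\alpha\Gamma_t^i\,\partial_{\bar\alpha}\Gamma_t^j\prod_{l\ne i,j}\Gamma_t^l\Big],$$
with all factors evaluated at $\alpha=0$, $x=\xi_t$.

When each $x_l$ is multiplied by $z_l$, the product of these factors is multiplied by $z_i/z_j$. Also $\xi^l_{t+1}=z_l\xi^l_t+O(|\alpha_t|+1-R)$ and $\tilde W_{t+1}=\tilde W_t+O(|\alpha_t|)$. By Step 1,
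$$v_{t+1}^{ij}=(z_i/z_j)\,v_t^{ij}+O(n^{-1/4}).$$
Since $z_i\ne z_j$, summation by parts gives $v_{n_2}-v_n=O(n^{-1/4}\log n)$.

*Step 3: comparison with the Gaussian field.* The law of $\log u_\infty$ gives
$$\mathbb E\prod_{j\le k}e_j(u_\infty(Rz_j))\prod_{l\text{ inner}}e_l(u_\infty(z_l))=(\mathcal G+o(1))(1-R^2)^{-\Delta}.$$
By Lemma 4(b) we may replace $u_\infty$ by $u_{n_2}$ in the first product and by $u_n$ in the second, at cost $O(n^{-1/2})$. By Step 2 we may then replace the first product by $\prod_je_j(u_n(Rz_j))G_n^j(\xi_n^j)$.

The zeros of $u_n$ have a rotation-invariant law. So with probability $1-O(1/n)$, none has argument within $n^{-2}$ of any $\arg z_j$. The function $B_n$ is a Blaschke product of degree $n$ whose nonzero zeros are the reflections of those of $u_n$. On this event, therefore, $\log u_n(Rz_j)-\log u_n(z_j)$ and $1-|\xi_n^j|^2$ are $O(1/n)$. Altogether,
$$(\mathcal G+o(1))(1-R^2)^{-\Delta}=\mathbb EW_n\prod_jG_n^j(1)+O(n^{-1/5}).$$
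The left side has order $n^{4\Delta}$, which dominates the error.

The same relation holds for the system consisting of site $j$ alone, with $\mathcal G=1$. Dividing, we get $\mathbb EW_n/\prod_j\mathbb Ee_j(u_n(z_j))\to\mathcal G$. Finally, rotation invariance gives
$$\mathbb Ee_j(u_n(z_j))=\prod_{i=1}^{n-1}{}_2F_1(-a_j,-b_j;\kappa i+1;1).$$
By Gauss's formula these are the factors defining $\mathcal C(a_j,b_j)$. ∎

## 5. Expansion of each Fourier mode

Write $\Lambda=n\delta$. Since $\operatorname{Re}\Delta_m\to-\infty$, we may take $r$ so large that $\operatorname{Re}\Delta_m\le-K-1$ for $|m|>r$. Put
$$\Psi^m_{[n]}=\sum_{p\le P}n^{-p}\Psi^m_p,\qquad Y^m_{[n]}=\sum_{p\le P}n^{-p}Y_p^m,\qquad\hat\mu_n(G)=\sum_{|m|\le r}\mathcal A^mz^{nm}n^{\Delta_m}\Psi_{[n]}^m(x^{-m}G).$$

**Proposition 9.** Let $P$ be large and $\Lambda\ge C$. Then $|\mathcal A^mn^{\Delta_m}|\le C\mathfrak M\Lambda^\sigma$ for $|m|\le r$, and
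$$|\mu_n(x^\omega)-\hat\mu_n(x^\omega)|\le C\langle\omega\rangle^C\mathfrak M\Lambda^{-K}\qquad(\omega\in\Omega).$$

*Proof.* Throughout, $n\ge n_*=\lceil C/\delta\rceil$ and $P\ge K+\sigma$. For $m\in Q$ let $j^m_n=\mu_n(x^mY^m_{[n]})$. Lemma 5, Proposition 7 and Lemma 4(d) give
$$j^m_{n+1}=z^m(1+1/n)^{\Delta_m}j^m_n+O\big(\langle m\rangle^C\mathfrak M\,n^{-1}\Lambda^{\sigma-P}\big). \tag{13}$$
Indeed, the terms up to order $n^{-P}$ cancel, and the rest are $O(\langle m\rangle^Cn^{-P-1}\delta^{-P}\mathbb E|W_n|)$. The Taylor remainders of $(1+1/n)^{\Delta_m}$ are polynomially bounded in $m$ because $\operatorname{Re}\Delta_m$ is bounded above.

*The modes $|m|>r$.* Iterating (13) from $n_*$ gives
$$j_n^m=O(\langle m\rangle^C\mathfrak M\Lambda^{-K}). \tag{14}$$

*The modes $|m|\le r$.* For large $P$, (13) shows that $z^{-nm}n^{-\Delta_m}j_n^m$ has a limit $\mathcal L^m$. Summing from $n$ to ∞ gives
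$$j_n^m=\mathcal L^mz^{nm}n^{\Delta_m}+O(\mathfrak M\Lambda^{\sigma-P}). \tag{15}$$

We claim that $\mathcal L^m=\mathcal A^m$. The number $\mathcal L^m$ is the value of $\mathcal L=\lim n^{-\Delta}\mu_n(Y_{[n]})$ at the shifted exponents. In the space of all exponents, on and off the circle, take a small convex neighbourhood of the segment from 0 to the shifted exponents. The number σ can be chosen uniformly there, in accordance with our convention. So for large $P$ the convergence is uniform there, and $\mathcal L$ is holomorphic.

For exponents as in Lemma 8 we have $|W_n|=1$. Hence $\mu_n(Y_{[n]})=\mathbb EW_n+O(1/n)$, and $\mathcal L=\mathcal A$. These exponents form a neighbourhood of 0 in a maximal totally real subspace. By the identity theorem, $\mathcal L=\mathcal A$ throughout. This proves the claim, and (15) gives the bound on $\mathcal A^mn^{\Delta_m}$.

*Bootstrap.* Let $\nu_n=\mu_n-\hat\mu_n$. By (10) and (6),
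$$\hat\mu_n(x^mY_{[n]}^m)=\mathbf 1_{|m|\le r}\,\mathcal A^mz^{nm}n^{\Delta_m}+O(\langle m\rangle^C\mathfrak M\Lambda^{\sigma-P}).$$
Together with (14) and (15) this gives
$$\nu_n(x^mY^m_{[n]})=O(\langle m\rangle^C\mathfrak M\Lambda^{-K})\qquad(m\in Q). \tag{16}$$
Lemma 5 and the equation for Ψ give
$$\nu_{n+1}(x^\omega)=z^\omega\nu_n(x^\omega)+\sum_{p=1}^Pn^{-p}\nu_n(S_pZx^\omega)+O(\langle\omega\rangle^C\mathfrak M\Lambda^{-K}). \tag{17}$$

Suppose that $|\nu_n(x^\omega)|\le C\langle\omega\rangle^C\mathfrak M\Lambda^{-s}$ for all ω and all $n\ge n_*$. This is true for $s=-\sigma$. We prove it for $s'=\min(s+1,K)$, with a larger $C$.

For $\omega\in Q$, use (16) and the bound $\|Y^m_{[n]}-1\|_{(C)}\le C'\langle m\rangle^{C'}/\Lambda$.

For $\omega\notin Q$ we may assume $n\ge2n_*$. Equation (17) becomes
$$\nu_{n+1}(x^\omega)=z^\omega\nu_n(x^\omega)+O(\langle\omega\rangle^C\mathfrak M\Lambda^{-s'}).$$
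Iterate it from $\lfloor n/2\rfloor$. By (5), $\sum_{i\ge0}|z^\omega|^i\le\langle\omega\rangle$ and $|z^\omega|^{n/2}\le2\langle\omega\rangle/n$. This gives the bound with $s'$.

After finitely many steps we reach $s=K$. ∎

## 6. High modes

The bound in Proposition 9 grows with ω, whereas the Fourier coefficients of Θ decay slowly. The next lemma handles large ω.

**Lemma 10.** Fix $\gamma\in(0,1)$, $J$ and $K'$, and put $\Lambda=N\delta$. If $\Lambda\ge C$, $|\omega'|\ge\Lambda^\gamma$ and $|\omega''|_1\le J$, then $|\mu_N(x^\omega)|\le C\mathfrak M\Lambda^{-K'}$.

*Proof.* Let $\epsilon=\Lambda^{-\gamma/2}$, $\ell=\lceil\epsilon^2N\rceil$ and $n'=N-\ell\ge N/2$. Condition on $\mathcal F_{n'}$. By Lemma 4(d), it suffices to show that the conditional expectation of $(W_N/W_{n'})\mathbf x_N^\omega$ is uniformly smaller than any power of $1/\Lambda$.

For $n'\le n<N$, realize $\alpha_n=\chi(g_n/\sqrt{\kappa n})$ with independent standard complex Gaussians $g_n$, where
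$$\chi(u)=u\sqrt{(1-e^{-|u|^2})/|u|^2}.$$
This function is smooth with bounded derivatives, and $D\chi(u)=\mathrm{Id}+O(|u|^2)$. Put
$$p_n=\sum_{j\le k}\frac{\omega_j}{|\omega'|}B_{n'}(z_j)z_j^{\,n-n'}.$$
Summing geometric series gives $\|p\|^2=\sum_n|p_n|^2=\ell+O(1/\delta)\asymp\ell$.

Let ∂ be the derivative in the variables $g$ along the unit vector $h=\mathrm i\bar p/\|p\|$. Call a smooth function $X(g)$ *controlled* if $\|\partial^iX\|_q\le C_{i,q}$ for all $i\ge0$ and all $q$, once Λ is large in terms of $i$ and $q$. Sums and products of controlled functions are controlled. So are their compositions with smooth functions that are bounded together with all derivatives.

Fix $|\zeta|\le1$ and put $u=u_N(\zeta)/u_{n'}(\zeta)$. By (2), the vector $(u,uB_N)^T$ is obtained from $(1,B_{n'})^T$ by applying the independent matrices
$$D(1-X_n),\qquad D=\begin{pmatrix}1&0\\0&\zeta\end{pmatrix},\qquad X_n=\begin{pmatrix}0&\alpha_n\\\bar\alpha_n&0\end{pmatrix}.$$
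Let $U_{t,s}$ be their product over $s\le n<t$. Then
$$U_{t,s}-D^{t-s}=-\sum_{s\le n<t}D^{t-n}X_nU_{n,s}$$
is a sum of martingale differences. The inequalities of Burkholder and Gronwall give $\|U_{t,s}-D^{t-s}\|_q\le C\epsilon$.

Also $|\partial^iX_n|\le C(|h_n|/\sqrt N)^i$ for $i\ge1$, and $\sum_n|h_n|/\sqrt N\le C\epsilon$. By the Leibniz rule, $\|\partial^iU_{N,n'}\|_q\le C\epsilon^i$.

As in Lemma 4(a), $1/u$ and $W_N/W_{n'}$ have bounded moments. Burkholder's inequality gives $\|\log u\|_q\le C\epsilon$. Hence $\epsilon^{-1}\log u$ and $B_N(\zeta)$ are controlled, uniformly in ζ. By Minkowski's inequality, $W_N/W_{n'}$ is controlled too.

Up to a constant of modulus one, our expectation is $\mathbb E[Xe^{\mathrm i\lambda\Phi}]$, where
$$X=\frac{W_N}{W_{n'}}\mathbf x_N^{\omega''},\qquad\Phi=-\frac2\epsilon\operatorname{Im}\sum_{j\le k}\frac{\omega_j}{|\omega'|}\log\frac{u_N(z_j)}{u_{n'}(z_j)},\qquad\lambda=\epsilon|\omega'|\ge\Lambda^{\gamma/2}.$$
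Both $X$ and Φ are controlled. In the Leibniz formula for $\partial U_{N,n'}$, replace the partial products by powers of $D$, and replace $\partial\alpha_n$ by $h_n/\sqrt{\kappa n}$. This gives, in every $L^q$,
$$\partial\Phi=\frac2{\epsilon\|p\|}\sum_n\frac{|p_n|^2}{\sqrt{\kappa n}}+O(\epsilon).$$
The first term is at least some $c>0$.

We may therefore multiply $X$ by a smooth cutoff in $\partial\Phi$, equal to 1 on $[c/2,\infty)$ and to 0 on $(-\infty,c/4]$. The cost is $O(\epsilon^q)$ for any $q$. Gaussian integration by parts then gives
$$\mathbb E[Xe^{\mathrm i\lambda\Phi}]=\frac1{\mathrm i\lambda}\,\mathbb E\Big[e^{\mathrm i\lambda\Phi}\,\big(2\operatorname{Re}\langle g,h\rangle-\partial\big)\frac X{\partial\Phi}\Big].$$
The new amplitude is controlled and is supported in $\{\partial\Phi\ge c/4\}$. Iterating gains any power of $1/\lambda$. ∎

## 7. Proof of Theorem 1

Let $\Lambda=N\delta$, and take $r,P$ as in Proposition 9. We make two approximations in (3).

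*Smoothing the singular factors.* Let $t=\Lambda^L$. Multiply the $j$-th factor of Θ, for $j\le k$, by $\psi(t|1-x_j|)$. Here ψ is smooth with values in $[0,1]$, vanishes on $[0,1]$, and equals 1 on $[2,\infty)$.

This changes the integrand only on an event whose conditional probability given the $\alpha_n$ is $O(1/t)$. The error is $O(\mathfrak M\Lambda^\sigma t^{-c})$. For bounded Θ this follows from Lemma 4(d). For $\mathfrak M=\delta^{-\sigma}$ it follows from Lemma 4(c) and Hölder's inequality.

The new Fourier coefficients satisfy $\tilde\theta_j(i)=\theta_j(i)+O(t^{-c})$ and are bounded. The new factors have $C^2$ norm $O(t^3)$, so $\sum_i|\tilde\theta_j(i)|\le Ct^3$. Fix $L$ so that $\Lambda^\sigma t^{-c}\le\Lambda^{-K}$.

*Truncating the other factors.* Multiply the inner variables $x_l$ and the outer variables $x_l^{-1}$ by $s\in[0,1]$. The logarithm of the off-circle part of Θ is bounded, and its $i$-th derivative in $s$ is at most
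$$C\sum_{l>k}(|a_l|+|b_l|)\big(d_l|B_N(\zeta_l)|\big)^i.$$
By the chain rule and Hölder's inequality, the Taylor remainder of order $J$ of the off-circle part obeys the same bound with $i=J$. By Lemma 4(b) it is $O(N^{-J/2})$ in every $L^q$. By Lemma 4(c), dropping it costs $O(t^{3k}N^{\sigma-J/2})$. For large $J>2P$ this is $O(\mathfrak M\Lambda^{-K})$.

Averaging over η now gives
$$D_N(f)=\sum_{\omega\in\Omega,\ |\omega''|_1<J}\tilde\theta(\omega)\mu_N(x^\omega)+O(\mathfrak M\Lambda^{-K}).$$

By Lemma 10 and (12), the terms with $|\omega'|\ge\Lambda^\gamma$ contribute $O(t^{3k}\mathfrak M\Lambda^{-K'})$. This is negligible for large $K'$.

In the other terms, replace $\mu_N$ by $\hat\mu_N$. By Proposition 9 and (12), this costs $O(\mathfrak M\Lambda^{C\gamma-K})$, where $C$ does not depend on γ. Choose γ with $C\gamma\le1$.

The functional $\hat\mu_N$ is supported on bounded $|\omega'|$ and on $|\omega''|_1\le2P$. So we may remove the restrictions on ω and replace $\tilde\theta$ by θ, at cost $O(\mathfrak M\Lambda^\sigma t^{-c})$. By (11) and the identity $\theta(\omega)=\theta^m(\omega-m)$,
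$$\sum_\omega\theta(\omega)\hat\mu_N(x^\omega)=\sum_{|m|\le r}z^{Nm}N^{\Delta_m}\mathcal A^m\theta^m(0)\sum_{p\le P}\frac{c_p^m}{N^p}=\sum_{|m|\le r}z^{Nm}\mathcal R_N^P(a-m,b+m).$$
The total error is $O(\mathfrak M\Lambda^{1-K})$. Since $K$ is arbitrary, the theorem follows from §2.1. ∎

## 8. The Sine_β process

The points $N\arg w_i$ converge in law to Sine_β [KS, N]. We also use two results of Assiotis and Najnudel [AN, Theorem 1.8 and Proposition 3.5]. First, $\rho_k$ is continuous. Second, for $f=\prod_j|w-z_j|^\beta$, that is $a_j=b_j=\kappa$ and $V=0$,
$$\prod_{i<j}|z_i-z_j|^\beta\,D_n(f)\le Cn^{k\kappa}\quad\text{for all }n\text{ and }z. \tag{18}$$

*Proof of Theorem 2.* Let $z_j=e^{\mathrm iy_j/N}$. By the value of the Dyson integral, the rescaled correlation functions of the finite ensemble are
$$(2\pi)^k\rho_k^{(N)}(y)=\gamma_{N,k}\prod_{i<j}|z_i-z_j|^\beta D_{N-k}(f),\qquad\gamma_{N,k}\sim\big(\Gamma(1+\kappa)(\kappa N)^{-\kappa}\big)^k.$$
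The case $k=1$ shows that $\mathcal C(\kappa,\kappa)=\kappa^\kappa/\Gamma(1+\kappa)$.

By (18), these functions are bounded uniformly in $N$ for each $k$. So the numbers of points in bounded sets have bounded moments of all orders, and $\rho_k^{(N)}dy\to\rho_k\,dy$ vaguely.

Apply Theorem 1 with $\mathfrak M=D_{\lceil1/\delta\rceil}(f)$. Since $N\delta\to d$, (18) shows that the resulting error in $\rho_k^{(N)}$ is $O(d^{-K})$.

At the exponents $(\kappa-m_j,\kappa+m_j)$ we have $\Delta_m=k\kappa-|m|^2/\kappa$. Using $(1-z_i/z_j)/(1-z_j/z_i)=-z_i/z_j$ and $\sum m_j=0$, we find
$$\mathcal G^m=z^{km}\prod_{i<j}|z_i-z_j|^{-\beta+2m_im_j/\kappa}.$$
For an integer $m$, Euler's limit formula for Γ gives
$$\frac{\mathcal C(\kappa-m,\kappa+m)}{\mathcal C(\kappa,\kappa)}=\lim_{N\to\infty}N^{m^2/\kappa}\prod_{n=1}^N\prod_{i=1}^{|m|}\frac{\kappa n+1-i}{\kappa n+i}=A_m.$$
Finally, $z_i/(z_i-z_j)=N/(\mathrm i(y_i-y_j))+O(1)$. So $N^{-p}c_p^m$ converges to a homogeneous polynomial $\Pi_{m,p}$ of degree $p$.

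Since $2\sum_{i<j}m_im_j=-|m|^2$, the main terms converge locally uniformly to those in Theorem 2. The estimate therefore holds for $\rho_k$ almost everywhere, and everywhere by continuity. ∎

*Proof of Corollary 3.* Take $z_1=1$, $z_2=e^{\mathrm iy/N}$ and $a=-b=(s,-s)$. Then $f=e^{-\mathrm isy/N}e^{2\pi \mathrm is\mathbf 1}$, where $\mathbf 1$ is the indicator of the arc from $z_1$ to $z_2$. So $\mathfrak M=1$ and $D_N(f)\to e^{-\mathrm isy}\,\mathbb Ee^{2\pi \mathrm is\mathcal N(y)}$.

For $t\in s+\mathbb Z$, the shift $m=(s-t,t-s)$ gives the exponents $a-m=-(b+m)=(t,-t)$. For this shift,
$$z^{Nm}=e^{\mathrm i(t-s)y},\qquad N^{\Delta_m}\mathcal G^m=(N|z_1-z_2|)^{-2t^2/\kappa}.$$
As above, $N^{-p}c_p^m\to q_p(t)y^{-p}$ for a polynomial $q_p$. Let $N\to\infty$ in Theorem 1. ∎
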